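\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\cn}{\mathcal{N}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A degree counting formula]{A degree counting formula for the Dirichlet problem with the critical Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Leray--Schauder degree of the set of all positive solutions of $-\Delta u=u^{(n+2)/(n-2)}$, with zero boundary values, in a smooth bounded domain of $\mr^n$, $n\ge3$.
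The only hypothesis is a generic condition on Green's function. No bound on the energy, no symmetry and no nondegeneracy of solutions is assumed.
The degree equals $\chi(\Omega)-1$ plus a finite signed count of equilibrium configurations of several points, and the formula refines to a set of Morse relations.
The additional terms cannot be expressed through the topology of the domain: every integer is the degree of an arbitrarily small smooth perturbation of one explicit annulus.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\mr^n$, $n\ge3$, be a smooth bounded domain and $p=(n+2)/(n-2)$. We are concerned with the problem
\begin{equation}\label{eq-main}
\left\{\begin{array}{rll}
-\Delta u&=u^{p-\ep}&\text{in }\Omega,\\
u&>0&\text{in }\Omega,\\
u&=0&\text{on }\pa\Omega,
\end{array}\right.
\end{equation}
and above all with the case $\ep=0$, which we call the \emph{critical problem}.
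The critical problem has no solution if $\Omega$ is star-shaped (Poho\v{z}aev \cite{Po}). It has one if $\Omega$ has a small hole (Coron \cite{Co}) or, more generally, nontrivial reduced homology with $\mathbb{Z}_2$ coefficients (Bahri and Coron \cite{BC}).
Topology is not the whole story, since Dancer \cite{Da}, Ding \cite{Di} and Passaseo \cite{Pa} found solutions in contractible domains.
It is natural to ask for a quantity, attached to the geometry of $\Omega$, which counts the solutions.

Much more is known about the solutions which blow up as $\ep\downarrow0$.
Han \cite{H} and Rey \cite{R1} related concentration at one point to the Robin function.
Bahri, Li and Rey \cite{BLR} for $n\ge4$, and Rey \cite{R2} for $n=3$, described the solutions with several bubbles and the change that they cause in the topology of the level sets of the energy. Musso and Pistoia \cite{MP} constructed such solutions by a finite dimensional reduction.
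Their Morse index was found in \cite{BLR} for $n \ge 4$, and in all dimensions by Choi, Kim and Lee \cite{CKL}, who extended the work of Grossi and Pacella \cite{GP} on one bubble.
Li, Wei and Zou \cite{LWZ} proved their local uniqueness and counted them under nondegeneracy assumptions.

Our purpose is to pass from the solutions which blow up to those which do not, and so to obtain the algebraic number of solutions of the critical problem.

\medskip
Let $G$ be the Dirichlet Green's function of $-\Delta$ in $\Omega$. Write $G(x,y)=\gamma_n|x-y|^{2-n}-H(x,y)$, where $\gamma_n^{-1}=(n-2)|S^{n-1}|$, and let $\tau(x)=H(x,x)$ be the Robin function. On
\[F_m=\{\bx=(x_1,\dots,x_m)\in\Omega^m: x_i\ne x_j\text{ for }i\ne j\}\]
we consider the symmetric matrix $M(\bx)$ of \cite{BLR},
\[M_{ii}(\bx)=\tau(x_i),\qquad M_{ij}(\bx)=-G(x_i,x_j)\quad(i\ne j).\]
Its least eigenvalue $\rho_m(\bx)$ is simple, and hence smooth. Put
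\[K_m=\{\bx\in F_m:\rho_m(\bx)\ge0,\ \nabla\rho_m(\bx)=0\}.\]
We call $\Omega$ \emph{nonresonant} if $0$ is a regular value of $\rho_m$ for every $m$, that is, if $\rho_m>0$ on $K_m$. This condition goes back to \cite{BLR}.

Our first theorem shows that the quantities to be compared are well defined.

\begin{thm}\label{thm-cpt}
Let $\Omega\subset\mr^n$ be a smooth bounded domain, $n\ge3$.
\begin{enumerate}
\item Each $K_m$ is a compact subset of $F_m$, and $K_m$ is empty for large $m$.
\item For almost every small $t>0$, the domain $\Omega_t=\{x\in\Omega:\dist(x,\pa\Omega)>t\}$ is nonresonant.
\item If $\Omega$ is nonresonant, there is $R>1$ such that $R^{-1}<\|u\|_\infty<R$ for every solution $u$ of the critical problem.
\end{enumerate}
\end{thm}

The nonzero fixed points of the compact map $T_\ep(u)=(-\Delta)^{-1}u_+^{p-\ep}$ of $C(\overline\Omega)$ are the solutions of \eqref{eq-main}. For a nonresonant domain we can therefore define
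\begin{align*}
d(\Omega)&=\deg\left(\mathrm{Id}-T_0,\{R^{-1}<\|u\|_\infty<R\},0\right),\\
e_m(\Omega)&=\frac1{m!}\deg\left(\nabla\rho_m,\{\rho_m>0\},0\right).
\end{align*}
The first is a Leray--Schauder degree and the second a Brouwer degree. The number $e_m(\Omega)$ is an integer because permutations act freely on $F_m$. We can now state the main result.

\begin{thm}\label{thm-deg}
If $\Omega$ is nonresonant, then
\begin{equation}\label{eq-deg}
d(\Omega)=\chi(\Omega)-1+\sum_{m\ge2}(-1)^{m-1}e_m(\Omega),
\end{equation}
where $\chi$ is the Euler characteristic and the sum is finite.
\end{thm}

\begin{cor}\label{cor-ex}
Let $\Omega$ be nonresonant and suppose that the right-hand side of \eqref{eq-deg} is not zero.
Then the critical problem has a solution. If all of its solutions are nondegenerate, there are at least $|d(\Omega)|$ of them.
Moreover, \eqref{eq-main} has a solution with $R^{-1}<\|u\|_\infty<R$ for every small $\ep$ of either sign.
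\end{cor}

Next, we refine \eqref{eq-deg} so as to keep track of the Morse indices. Define
\begin{equation}\label{eq-Phi}
\Phi_m(\bx,\Lambda)=\frac12\Lambda^TM(\bx)\Lambda-\sum_{i=1}^m\log\Lambda_i\quad\text{on }F_m\times(0,\infty)^m.
\end{equation}

\begin{thm}\label{thm-morse}
Let $\Omega$ be nonresonant. Assume that the solutions $u$ of the critical problem, if any, and the critical points $z$ of the functions $\Phi_m$ are nondegenerate. Then they are finite in number, and
\begin{equation}\label{eq-morse}
1+\sum_ut^{\ind(u)}+\sum_{m\ge1}\frac{t^m}{m!}\sum_{\nabla\Phi_m(z)=0}t^{\ind(z)}=(1+t)Q(t)
\end{equation}
for a polynomial $Q$ with nonnegative integer coefficients.
\end{thm}

\noindent In particular, a solution exists whenever the left-hand side of \eqref{eq-morse}, with the sum over $u$ removed, is not of the form $(1+t)Q(t)$.

Finally, we evaluate the formula on the annuli $A_T=\{e^{-T}<|x|<e^T\}$ and on their perturbations. Let $T_*$ be the unique positive root of
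\begin{equation}\label{eq-T}
\sum_{l\ge0,\ l\text{ even}}\binom{l+n-3}{l}\frac1{1+e^{(2l+n-2)T}}=2^{-n}.
\end{equation}
For $n=3$ the ratio $e^{2T_*}$ of the two radii is slightly larger than $49$.

\begin{thm}\label{thm-ann}
Let $n\ge3$.
\begin{enumerate}
\item If $T>T_*$, then $A_T$ is nonresonant and $d(A_T)=(-1)^{n-1}$.
\item For almost every $T<T_*$ the annulus $A_T$ is nonresonant. For these $T$, we have $d(A_T)=-1$ if $n$ is even and $d(A_T)=0$ if $n$ is odd.
\item For every $k\in\mathbb{Z}$ there are nonresonant domains $\Omega$, arbitrarily close to $A_{T_*}$ in the $C^\infty$ sense, with $d(\Omega)=k$.
\end{enumerate}
\end{thm}

\begin{rem}
By (3), the diffeomorphism type of $\Omega$ neither determines nor bounds the degree.
By (2), the degree may vanish although a solution exists, since every annulus carries a radial one. So our results give sufficient conditions for solvability, and not a characterization. They also leave out resonant domains.
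\end{rem}

The plan of the proof is to subtract the contribution of the blowing-up solutions from the total degree of the subcritical problem, which is $-1$.
This plan is taken from Y.~Y.~Li's work on prescribed scalar curvature \cite{Li1,Li2}, where on $S^4$ the answer also involves the least eigenvalue of an interaction matrix.
We use the local blow-up analysis of Schoen \cite{S} and Li \cite{Li1}, and the reduction of \cite{BLR,R2,MP}, as known results.
The closest earlier statement is the computation of the difference of topology in \cite{BLR,R2}, which concerns a fixed number of bubbles at a fixed energy level.
To sum over all levels, one needs control of the equilibrium configurations which is uniform in the number of points. Unlike in \cite{Li2}, these points are not confined to the critical set of a given function.
Lemma \ref{lem-bal} provides this control. It is flexible enough to deform $\Phi_m$ into $\rho_m$, and to change the conformal factor, without any nondegeneracy assumption.

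\medskip
Let us mention some related results.
The degree is a topological invariant for the Yamabe problem, in the cases where compactness holds \cite{S,DK}, and for the mean field equation \cite{CL}. Theorem \ref{thm-ann} shows that the present problem behaves differently.
In convex domains there are no equilibria of several points, by a theorem of Grossi and Takahashi \cite{GT}.
There one expects uniqueness for every subcritical exponent. This was recently proved in the plane \cite{BCDT,CLPZZ}. It is open for $n\ge3$, and we do not settle it here.

\medskip
The paper is arranged as follows.
Section \ref{sec-pre} contains the finite dimensional estimates and the quoted results on blow-up.
In Section \ref{sec-cpt} we prove Theorem \ref{thm-cpt}.
In Section \ref{sec-bub} we compute the degree carried by the solutions with $m$ bubbles, and in Section \ref{sec-main} we deduce Theorems \ref{thm-deg} and \ref{thm-morse}.
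Section \ref{sec-ann} treats the annuli.

\bigskip
\noindent\textbf{Notations.}

\medskip\noindent- $\|\cdot\|$ is the norm $\|\nabla\cdot\|_{L^2}$ of $H^1_0(\Omega)$, and $\ind$ denotes the Morse index.

\medskip\noindent- $U_{\delta,x}(y)=(n(n-2))^{\frac{n-2}4}\big(\delta/(\delta^2+|y-x|^2)\big)^{\frac{n-2}2}$ is the standard bubble, and $PU_{\delta,x}=(-\Delta)^{-1}U_{\delta,x}^p\in H^1_0(\Omega)$.

\medskip\noindent- $c_1=\big(\int_{\mr^n}U_{1,0}^p\big)^2$, $c_2=\frac{(n-2)^2}{4n}\int_{\mr^n}U_{1,0}^{p+1}$ and $c_*=\frac{2c_2}{(n-2)c_1}$.

\medskip\noindent- If the zeros of a map in an open set form a compact set, the degree on that open set means the degree on a small neighborhood of the zeros.

\medskip\noindent- Inequalities between vectors are meant componentwise.

\section{Preliminaries}\label{sec-pre}
The off-diagonal entries of $M(\bx)$ are negative. By the Perron--Frobenius theorem, $\rho_m(\bx)$ is simple, it has a positive unit eigenvector $\Lambda$, and no other eigenvalue has a positive eigenvector. Also $\nabla\rho_m=\nabla_{\bx}(\Lambda^TM\Lambda)$, where $\Lambda$ is held fixed. Hence $\Omega$ is resonant if and only if, for some $m$, there are $\bx\in F_m$ and $\Lambda>0$ with
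\begin{equation}\label{eq-res}
M(\bx)\Lambda=0,\qquad\nabla_{\bx}\big(\Lambda^TM(\bx)\Lambda\big)=0.
\end{equation}

We begin with a property of Green's function. Write $d_x=\dist(x,\pa\Omega)$. For $x$ near $\pa\Omega$, let $\nu_x$ be the outer unit normal at the nearest boundary point.

\begin{lem}\label{lem-green}
There is $d_0>0$ such that if $d_x\le d_0$, then
\[\nu_x\cdot\nabla\tau(x)\ge\frac{\tau(x)}{2d_x},\]
and $\nu_x\cdot\nabla_xG(x,y)<0$ for every $y$ with $d_y\ge d_x$ and $|x-y|\ge d_x/2$.
\end{lem}
\begin{proof}
Let $d_{x_k}\to0$. After a rigid motion and a dilation by $1/d_{x_k}$, the point $x_k$ becomes $e_n$, the vector $\nu_{x_k}$ becomes $-e_n$, and the domains converge locally smoothly to $\{z_n>0\}$.
The Robin functions converge in $C^1_{\rm loc}$ to $\gamma_n(2z_n)^{2-n}$. Thus $d_{x_k}\nu_{x_k}\cdot\nabla\tau(x_k)/\tau(x_k)\to n-2$, which gives the first claim.

Suppose that the second claim fails for points $y_k$. Let $\eta_k$ be the rescaled points, and $G_k$ the Green's functions of the rescaled domains.
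If $\eta_k\to\eta$ along a subsequence, then $\eta_n\ge1$ and $\eta\ne e_n$. Denoting by $\bar\eta$ the reflection of $\eta$ in $\{z_n=0\}$, we get
\[\pa_{z_n}G_k(e_n,\eta_k)\to(n-2)\gamma_n\left(\frac{\eta_n-1}{|e_n-\eta|^n}+\frac{\eta_n+1}{|e_n-\bar\eta|^n}\right)>0.\]
If $|\eta_k|\to\infty$, we use the interior and boundary Harnack inequalities. A subsequence of $G_k(\cdot,\eta_k)/G_k(e_n,\eta_k)$ then converges to a positive harmonic function in the half-space which vanishes on the boundary. That function is $z_n$, so again $\pa_{z_n}G_k(e_n,\eta_k)>0$ for large $k$.
Both cases contradict the choice of $y_k$.
\end{proof}

Given $L\ge0$, we say that $(\bx,\Lambda)\in F_m\times(0,\infty)^m$ is \emph{$L$-balanced} if
\begin{equation}\label{eq-bal}
(M\Lambda)_i\ge0\quad\text{and}\quad\big|\nabla_{x_i}(\Lambda^TM\Lambda)\big|\le L\,\Lambda_i(M\Lambda)_i\qquad\text{for }i=1,\dots,m.
\end{equation}

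\begin{lem}\label{lem-bal}
There is $\sigma>0$, depending on $\Omega$ and $L$ but not on $m$, such that every $L$-balanced pair satisfies
\[d_{x_i}\ge\sigma,\qquad|x_i-x_j|\ge\sigma,\qquad\Lambda_i\ge\sigma\Lambda_j\qquad(i\ne j).\]
In particular, $m$ is bounded.
\end{lem}
\begin{proof}
The first condition in \eqref{eq-bal} gives
\begin{equation}\label{eq-pair}
G(x_i,x_j)\Lambda_j\le\tau(x_i)\Lambda_i,
\end{equation}
and so $G(x_i,x_j)^2\le\tau(x_i)\tau(x_j)$.
Let $a=\min_id_{x_i}$, attained at $x_1$ say. By the maximum principle, $H(x_i,x_j)\le\gamma_na^{2-n}$ for all $i,j$. Hence $|x_i-x_j|^{2-n}\le2a^{2-n}$, and $|x_i-x_j|\ge a/2$ for $i\ne j$.

If $a\le d_0$, Lemma \ref{lem-green} applies to $x=x_1$ and $y=x_j$ for every $j\ge2$. Therefore
\[\nu_{x_1}\cdot\nabla_{x_1}(\Lambda^TM\Lambda)=\Lambda_1^2\,\nu_{x_1}\cdot\nabla\tau(x_1)-2\Lambda_1\sum_{j\ge2}\Lambda_j\,\nu_{x_1}\cdot\nabla_xG(x_1,x_j)\ge\frac{\Lambda_1^2\tau(x_1)}{2a}.\]
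By \eqref{eq-bal}, the left-hand side is at most $L\Lambda_1^2\tau(x_1)$. So either $a>d_0$ or $2La\ge1$.
This proves the first two bounds. The third follows from them and \eqref{eq-pair}.
\end{proof}

\begin{rem}\label{rem-unif}
The proofs do not change if $\Omega$ varies in a smooth family indexed by a compact interval. So $\sigma$ is uniform in such a family.
\end{rem}

We will apply the following elementary principle several times.

\begin{lem}\label{lem-red}
Let $f(a,b)$ be a $C^2$ function, where $a$ varies in a finite dimensional manifold and $b$ in an open subset of the fiber over $a$ of a Hilbert bundle. In the infinite dimensional case, assume that the total space is identified with an open subset of a Hilbert space, in which $\nabla f$ is a compact perturbation of the identity.
Suppose that each $f(a,\cdot)$ has exactly one critical point $b(a)$, and that it is nondegenerate with Morse index $j$. Put $\hat f(a)=f(a,b(a))$.

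Then $\hat f\in C^2$, and the critical points of $f$ and of $\hat f$ correspond to each other. Nondegenerate ones correspond to nondegenerate ones, and the Morse indices differ by $j$. If the critical set is compact, then $\deg\nabla f=(-1)^j\deg\nabla\hat f$.
\end{lem}
\begin{proof}
The map $b(a)$ is $C^1$ by the implicit function theorem. In a local trivialization, $\hat f'=f_a$ and $\hat f''=f_{aa}-f_{ab}f_{bb}^{-1}f_{ba}$. At a critical point the Hessian of $f$ is thus congruent to $\hat f''\oplus f_{bb}$.
For the last claim, add to $f$ a $C^1$-small function of $a$ which makes $\hat f$ a Morse function. This changes neither degree, and each degree is then the sum of $(-1)^{\ind}$ over the critical points.
\end{proof}

For a smooth positive function $w$ on $\overline\Omega$, set $M^w_{ij}=w(x_i)w(x_j)M_{ij}$, and let $\rho_m^w$ be the least eigenvalue of $M^w$.
Suppose that $\Lambda'>0$, $M^w\Lambda'\ge0$ and $\nabla_{\bx}(\Lambda'^TM^w\Lambda')=0$. Then the vector with components $\Lambda_i=w(x_i)\Lambda_i'$ satisfies
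\begin{equation}\label{eq-weight}
M\Lambda\ge0,\qquad\nabla_{x_i}(\Lambda^TM\Lambda)=-2\Lambda_i(M\Lambda)_i\nabla\log w(x_i).
\end{equation}
So $(\bx,\Lambda)$ is $L$-balanced with $L=2\|\nabla\log w\|_\infty$. The same computation shows that \eqref{eq-res} is solvable for $M$ exactly when it is solvable for $M^w$.

\begin{prop}\label{prop-fin}
Let $\Omega$ be nonresonant. The critical set of $\Phi_m$ is compact, and it is empty for large $m$. For every smooth positive $w$,
\[\deg\big(\nabla\Phi_m,F_m\times(0,\infty)^m,0\big)=\deg\big(\nabla\rho_m^w,\{\rho^w_m>0\},0\big)=m!\,e_m(\Omega).\]
Moreover $e_1(\Omega)=\chi(\Omega)$.
\end{prop}
\begin{proof}
For $0\le t\le1$, let $w^t$ be the $t$-th power of $w$ and put
\[\Phi^t(\bx,\Lambda)=\frac12\Lambda^TM^{w^t}(\bx)\Lambda-(1-t)\sum_{i=1}^m\log\Lambda_i-t\log|\Lambda|.\]
Then $\Phi^0=\Phi_m$. At a critical point of $\Phi^t$,
\begin{equation}\label{eq-hom}
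(M^{w^t}\Lambda)_i=\frac{1-t}{\Lambda_i}+\frac{t\Lambda_i}{|\Lambda|^2}>0,\qquad\Lambda^TM^{w^t}\Lambda=(1-t)m+t\in[1,m].
\end{equation}
By \eqref{eq-weight} and Lemma \ref{lem-bal}, $m$ is bounded, $\bx$ lies in a compact subset of $F_m$, and $\Lambda/|\Lambda|$ lies in a compact subset of $(0,\infty)^m$, uniformly in $t$.
By \eqref{eq-hom}, $|\Lambda|$ is bounded from below.
If $|\Lambda|\to\infty$ along a sequence of critical points, then $M^{w^t}\Lambda/|\Lambda|\to0$, and in the limit we obtain a solution of \eqref{eq-res}. This is excluded.
So the critical points stay in a compact set, and $\deg\nabla\Phi^0=\deg\nabla\Phi^1$.

A critical point of $\Phi^1(\bx,\cdot)$ is a positive eigenvector of $M^w$ with eigenvalue $|\Lambda|^{-2}$. There is none if $\rho^w_m(\bx)\le0$, and exactly one if $\rho_m^w(\bx)>0$. At this point the Hessian in $\Lambda$ is
\[M^w-\rho^w_m\,\mathrm{Id}+2\rho^w_m\,\Lambda\Lambda^T/|\Lambda|^2,\]
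which is positive definite, and the critical value is $\frac12+\frac12\log\rho_m^w(\bx)$.
Lemma \ref{lem-red} with $j=0$ gives the first equality. The second follows by taking $w=1$.

Finally $\rho_1=\tau>0$, and $\nabla\tau$ points outward near $\pa\Omega$ by Lemma \ref{lem-green}. The Poincar\'e--Hopf theorem gives $e_1(\Omega)=\chi(\Omega)$.
\end{proof}

We close the section with two known results. Fix a small $\ep_0>0$.
The first is the boundary estimate of de Figueiredo, Lions and Nussbaum \cite{FLN}; see also \cite{H}. It follows from the Kelvin transform, the method of moving planes, and the local $L^1$ bound obtained by testing with the first eigenfunction. The moving plane argument needs only that $s^{-p}s^{p-\ep}$ be nonincreasing in $s$, so the estimate is uniform down to $\ep=0$.

\begin{lem}\label{lem-bdry}
There are $r_0,C>0$ such that every solution of \eqref{eq-main} with $0\le\ep\le\ep_0$ satisfies $u(x)\le C$ whenever $d_x\le r_0$.
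\end{lem}

The second says that interior blow-up points are isolated and simple. It is due to Schoen, and is proved in \cite[Sections 2--4]{Li1} for a class of equations with variable coefficients which contains ours. Section 4 of \cite{Li1} is written on the sphere, but it uses the equation only near the blow-up points. In our case these stay away from $\pa\Omega$ by Lemma \ref{lem-bdry}. No bound on the energy is needed.

\begin{prop}\label{prop-Li}
Let $u_k$ solve \eqref{eq-main} with $\ep=\ep_k\ge0$, where $\ep_k\to0$ and $\|u_k\|_\infty\to\infty$.
Along a subsequence there are $m\ge1$, $\bx\in F_m$, $r>0$, points $x_{ik}\to x_i$ and numbers $\delta_{ik}\to0$ with the following properties.
\begin{enumerate}
\item $\delta_{ik}^{\ep_k}\to1$, and $\delta_{ik}^{(n-2)/2}u_k(x_{ik}+\delta_{ik}\,\cdot)\to U_{1,0}$ in $C^2_{\rm loc}(\mr^n)$.
\item $u_k\le CU_{\delta_{ik},x_{ik}}$ in $B(x_i,2r)$.
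\item $u_k$ is uniformly bounded on compact subsets of $\overline\Omega\setminus\{x_1,\dots,x_m\}$.
\end{enumerate}
\end{prop}

\section{Proof of Theorem \ref{thm-cpt}}\label{sec-cpt}
We first identify the possible limits of a sequence which blows up. For $\ep_k>0$ the identities below are those of \cite{BLR}. We derive them in a way that includes $\ep_k=0$.

\begin{prop}\label{prop-lim}
In the situation of Proposition \ref{prop-Li},
\begin{equation}\label{eq-H1}
\Big\|u_k-\sum_{i=1}^mPU_{\delta_{ik},x_{ik}}\Big\|\to0.
\end{equation}
Put $\delta_k=\delta_{1k}$. Along a subsequence, $(\delta_{ik}/\delta_k)^{(n-2)/2}\to\Lambda_i\in(0,\infty)$ and $c_*\ep_k\delta_k^{2-n}\to\kappa\in[0,\infty)$, and
\begin{equation}\label{eq-lim}
\Lambda_i(M(\bx)\Lambda)_i=\kappa\quad(1\le i\le m),\qquad\nabla_{\bx}\big(\Lambda^TM(\bx)\Lambda\big)=0.
\end{equation}
\end{prop}
\begin{proof}
Take $r$ so small that the balls $\overline{B(x_i,2r)}$ are disjoint and contained in $\Omega$, and let $D=\Omega\setminus\bigcup_i\overline{B(x_i,r)}$.
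By Green's representation formula and (1), we have $u_k\ge c\,\delta_{ik}^{(n-2)/2}$ on $\pa B(x_j,r)$. By (2), we have $u_k\le C\delta_{jk}^{(n-2)/2}$ there. So the $\delta_{ik}$ are comparable.

By (3) and elliptic estimates, a subsequence of $u_k$ converges uniformly on $\overline D$. The limit is a nonnegative superharmonic function, which vanishes near $\pa B(x_1,r)$ by (2). Hence it is zero.
The potential $u_k^{p-1-\ep_k}$ is then uniformly small in $D$, and the maximum principle gives $u_k\le C\delta_k^{(n-2)/2}$ in $D$.
Using this bound, (1), (2) and dominated convergence, we find that
\[u_k^{p-\ep_k}-\sum_iU_{\delta_{ik},x_{ik}}^p\to0\quad\text{in }L^{\frac{2n}{n+2}}(\Omega),\]
which proves \eqref{eq-H1}. In the same way, $\delta_k^{-(n-2)/2}u_k^{p-\ep_k}$ converges to the measure with mass $\sqrt{c_1}\Lambda_i$ at each $x_i$. Therefore
\begin{equation}\label{eq-out}
\delta_k^{-\frac{n-2}2}u_k\to\sqrt{c_1}\sum_j\Lambda_jG(\cdot,x_j)\quad\text{in }C^1_{\rm loc}(\Omega\setminus\{x_1,\dots,x_m\}).
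\end{equation}
Near $x_i$ write $\sum_j\Lambda_jG(x,x_j)=\Lambda_i\gamma_n|x-x_i|^{2-n}+h_i(x)$. The function $h_i$ is harmonic, and
\begin{equation}\label{eq-h}
h_i(x_i)=-(M\Lambda)_i,\qquad2\Lambda_i\nabla h_i(x_i)=-\nabla_{x_i}(\Lambda^TM\Lambda).
\end{equation}

Let $q_k=p+1-\ep_k$. On $B=B(x_i,r)$ we have the Poho\v{z}aev identities
\begin{align*}
0&=\int_{\pa B}\Big(\pa_\nu u_k\nabla u_k-\frac12|\nabla u_k|^2\nu+\frac{u_k^{q_k}}{q_k}\nu\Big),\\
\Big(\frac n{q_k}-\frac{n-2}2\Big)\int_Bu_k^{q_k}&=\int_{\pa B}\Big(r(\pa_\nu u_k)^2-\frac r2|\nabla u_k|^2+\frac{n-2}2u_k\pa_\nu u_k+\frac{ru_k^{q_k}}{q_k}\Big).
\end{align*}
The left-hand side of the second one is $(c_2+o(1))\ep_k$.
Divide both identities by $\delta_k^{n-2}$ and use \eqref{eq-out}. The boundary terms containing $u_k^{q_k}$ tend to zero.
The limits of the other boundary terms do not depend on $r$, because the limit function is harmonic in the punctured ball. Letting $r\to0$, we see that they equal $-c_1\Lambda_i\nabla h_i(x_i)$ and $-\frac{n-2}2c_1\Lambda_ih_i(x_i)$ respectively.
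Together with \eqref{eq-h}, this proves the convergence of $\ep_k\delta_k^{2-n}$ and \eqref{eq-lim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cpt}]
(1) A point of $K_m$, together with its positive eigenvector, is $0$-balanced. So the claim follows from Lemma \ref{lem-bal}.

(2) Let $G^t$, $M^t$ and $\rho^t_m$ refer to $\Omega_t$. They are smooth in $t$, and Hadamard's variational formula reads
\begin{equation}\label{eq-had}
\pa_tM^t_{ij}(\bx)=\int_{\pa\Omega_t}\pa_\nu G^t(\cdot,x_i)\,\pa_\nu G^t(\cdot,x_j)\qquad\text{for all }i,j.
\end{equation}
If $\Lambda$ is the positive unit eigenvector, then $\pa_t\rho_m^t=\int_{\pa\Omega_t}(\sum_i\Lambda_i\pa_\nu G^t(\cdot,x_i))^2>0$. So $0$ is a regular value of $(t,\bx)\mapsto\rho_m^t(\bx)$.
By the parametric form of Sard's theorem, for almost every $t$ it is a regular value of all the functions $\rho^t_m$.

(3) Testing \eqref{eq-main} with the first eigenfunction gives
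\begin{equation}\label{eq-low}
\|u\|_\infty^{p-1-\ep}\ge\lambda_1(\Omega).
\end{equation}
If there were no upper bound, Proposition \ref{prop-lim} would apply with $\ep_k=0$. Then $\kappa=0$, and \eqref{eq-lim} would be the resonance condition \eqref{eq-res}.
\end{proof}

\section{The degree of the $m$-bubble solutions}\label{sec-bub}
In this section and the next, $\Omega$ is nonresonant. For $\ep>0$, the solutions of \eqref{eq-main} are the nonzero critical points of the $C^2$ functional
\[I_\ep(u)=\frac12\int_\Omega|\nabla u|^2-\frac1{p+1-\ep}\int_\Omega u_+^{p+1-\ep},\qquad u\in H^1_0(\Omega).\]
Its gradient $\mathrm{Id}-T_\ep$ is a compact perturbation of the identity. For $z=(\bx,\Lambda)\in F_m\times(0,\infty)^m$ we set
\[V_z=\sum_{i=1}^mPU_{\delta_i,x_i},\qquad\delta_i^{n-2}=c_*\ep\Lambda_i^2.\]
Let $E_z$ be the orthogonal complement in $H_0^1(\Omega)$ of the $(n+1)m$ derivatives of $V_z$ with respect to $z$.

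By Proposition \ref{prop-fin}, we can fix an open set $\cu_m\Subset F_m\times(0,\infty)^m$ which is invariant under permutations and contains the critical set of $\Phi_m$. We take $\cu_m=\emptyset$ if that set is empty. Define
\[\cn_{m,\ep}=\{V_z+\phi:z\in\cu_m,\ \phi\in E_z,\ \|\phi\|<\eta\}.\]
The next lemma gathers the standard facts on the reduction.

\begin{lem}\label{lem-LS}
If $\eta>0$ is small, the following hold for all small $\ep>0$ and all $z\in\overline{\cu_m}$.
\begin{enumerate}
\item The set $\cn_{m,\ep}$ is open. On a neighborhood of its closure, $(z,\phi)$ are smooth coordinates, unique up to permutations. If $\|u_\ep-V_{z_\ep}\|\to0$ and $z_\ep\to z\in\cu_m$, then $u_\ep\in\cn_{m,\ep}$ for small $\ep$.
\item On $\{\phi\in E_z:\|\phi\|\le\eta\}$, the function $\phi\mapsto I_\ep(V_z+\phi)$ has exactly one critical point $\phi_\ep(z)$. This point is nondegenerate, has Morse index $m$, and satisfies $\|\phi_\ep(z)\|\to0$. The gradient at $\phi$ has norm at least $c\|\phi-\phi_\ep(z)\|$, with $c>0$ independent of $\ep$.
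\item For a suitable constant $C_{m,\ep}$, the function $\hat I_\ep(z)=I_\ep(V_z+\phi_\ep(z))$ satisfies
\[\hat I_\ep=C_{m,\ep}+c_1c_*\ep\,\Phi_m+o(\ep)\quad\text{in }C^1(\overline{\cu_m}).\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the parametrization of \cite[Proposition 7]{BC}. Part (3) is the expansion of the reduced energy in \cite{BLR,R2}; see \cite{MP,BMP} for this formulation, valid for all $n\ge3$.

We recall why (2) holds. The functions $PU_{\delta_i,x_i}$ are asymptotically orthogonal to each other and to $E_z^\perp$. Let $Y\subset E_z$ be the $m$-dimensional space spanned by their projections on $E_z$.
On $Y$ the form $I_\ep''(V_z)$ equals $(1-p+o(1))\|\cdot\|^2$. On the orthogonal complement of $Y$ in $E_z$ it is uniformly positive definite, by \cite[Proposition 3.1]{B}.
So its restriction to $E_z$ has index $m$ and a uniformly bounded inverse.
Since $\|\nabla I_\ep(V_z)\|\to0$, and the maps $I_\ep''$ are equicontinuous on bounded sets, (2) follows from the contraction principle.
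\end{proof}

Let $R$ be as in Theorem \ref{thm-cpt}. By \eqref{eq-low}, we may enlarge it so that $\|u\|_\infty>R^{-1}$ for all solutions with $|\ep|\le\ep_0$.
For small $|\ep|$ no solution has $\|u\|_\infty=R$, since otherwise a limit of such solutions would solve the critical problem and have norm $R$. Hence
\begin{equation}\label{eq-stab}
\deg\left(\mathrm{Id}-T_\ep,\{R^{-1}<\|u\|_\infty<R\},0\right)=d(\Omega)\quad\text{for small }|\ep|.
\end{equation}

\begin{prop}\label{prop-bub}
For small $\ep>0$, a solution of \eqref{eq-main} satisfies $\|u\|_\infty>R$ if and only if it belongs to some $\cn_{m,\ep}$, and this $m$ is unique. Moreover
\[\deg(\nabla I_\ep,\cn_{m,\ep},0)=(-1)^me_m(\Omega).\]
\end{prop}
\begin{proof}
Let $u_k$ be solutions with $\ep_k\downarrow0$ and $\|u_k\|_\infty>R$. By the choice of $R$, we have $\|u_k\|_\infty\to\infty$, so Proposition \ref{prop-lim} applies to a subsequence. Since $\Omega$ is nonresonant, $\kappa>0$.
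Define $z_k=(\bx_k,\Lambda_k)$ by $\bx_k=(x_{1k},\dots,x_{mk})$ and $\delta_{ik}^{n-2}=c_*\ep_k\Lambda_{ik}^2$.
Then $z_k\to(\bx,\Lambda/\sqrt\kappa)$, which is a critical point of $\Phi_m$ by \eqref{eq-lim}.
By \eqref{eq-H1} and Lemma \ref{lem-LS} (1), $u_k\in\cn_{m,\ep_k}$ for large $k$.

Conversely, a solution in $\cn_{m,\ep}$ equals $V_z+\phi_\ep(z)$ with $\|\phi_\ep(z)\|\to0$. So it concentrates, and its maximum tends to infinity. Also $\|u\|^2=m\int_{\mr^n}U_{1,0}^{p+1}+o(1)$, which determines $m$.

By Lemma \ref{lem-LS} (3), $\hat I_\ep$ has no critical point on $\pa\cu_m$, and
\[\deg(\nabla\hat I_\ep,\cu_m,0)=\deg(\nabla\Phi_m,\cu_m,0)=m!\,e_m(\Omega).\]
The last equality is Proposition \ref{prop-fin}. The set $\cn_{m,\ep}$ is a ball bundle over the quotient of $\cu_m$ by the free action of the permutations. On this quotient the degree of $\nabla\hat I_\ep$ is $e_m(\Omega)$.
Lemma \ref{lem-red} with $j=m$ completes the proof.
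\end{proof}

\section{Proofs of Theorems \ref{thm-deg} and \ref{thm-morse}}\label{sec-main}
\begin{proof}[Proof of Theorem \ref{thm-deg}]
Fix a small $\ep>0$. The fixed points of $T_\ep$ form a compact subset of $C(\overline\Omega)$. Their total index is $0$, and the index of $u=0$ is $1$; see \cite{FLN}. So the solutions of \eqref{eq-main} have total index $-1$.

The index of a relatively open and closed set of fixed points is the same in $H^1_0(\Omega)$ and in $C(\overline\Omega)$. To see this, put $X_0=L^{2n/(n-2)}(\Omega)$. Since the exponent is subcritical, $T_\ep$ is compact from $X_0$ to $H^1_0(\Omega)\subset X_0$. The usual bootstrap also gives a finite chain $X_0\supset X_1\supset\dots\supset X_l=C(\overline\Omega)$, whose other members are Lebesgue spaces, such that $T_\ep:X_j\to X_{j+1}$ is compact. The commutativity property of the fixed point index \cite{GD} applies to each of these inclusions.

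By \eqref{eq-stab} and Proposition \ref{prop-bub}, the additivity of the index now yields
\[-1=d(\Omega)+\sum_{m\ge1}(-1)^me_m(\Omega).\]
Since $e_1(\Omega)=\chi(\Omega)$, this is \eqref{eq-deg}.
\end{proof}

Corollary \ref{cor-ex} follows from \eqref{eq-deg} and \eqref{eq-stab}, because a nondegenerate solution has index $\pm1$.

\begin{proof}[Proof of Theorem \ref{thm-morse}]
Finiteness follows from nondegeneracy, Theorem \ref{thm-cpt} and Proposition \ref{prop-fin}.
By the implicit function theorem and compactness, for small $\ep>0$ the solutions with $\|u\|_\infty<R$ correspond one to one to the solutions of the critical problem. They are nondegenerate and have the same Morse indices.

We now modify $I_\ep$ in each set $\cn_{m,\ep}$. Choose $\zeta\in C_c^\infty(\cu_m)$, invariant under permutations and equal to $1$ near the critical set of $\Phi_m$. Put
\[g_\ep=\zeta\big(C_{m,\ep}+c_1c_*\ep\,\Phi_m-\hat I_\ep\big).\]
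This is a $C^2$ function whose $C^1$ norm is $o(\ep)$.
Let $\theta$ be a smooth function with $\theta=1$ on $[0,\eta/3]$ and $\theta=0$ on $[2\eta/3,\infty)$. Define
\[J_\ep(V_z+\phi)=I_\ep(V_z+\phi)+\theta(\|\phi\|)g_\ep(z)\quad\text{in }\cn_{m,\ep},\]
and $J_\ep=I_\ep$ outside these sets, which are disjoint if $\eta$ is small.

Where $\eta/3\le\|\phi\|\le\eta$, the $\phi$-derivative of $J_\ep$ is bounded away from zero by Lemma \ref{lem-LS} (2). Elsewhere $J_\ep-I_\ep$ depends only on the finite dimensional variable $z$. So $J_\ep$, like $I_\ep$, satisfies the Palais--Smale condition.
Its reduced function is $\hat I_\ep+g_\ep$. This function has no critical point where $\zeta\ne1$, and it equals $C_{m,\ep}+c_1c_*\ep\,\Phi_m$ near the critical set of $\Phi_m$.
By Lemma \ref{lem-red}, the critical points of $J_\ep$ in $\cn_{m,\ep}$ correspond to the critical points $z$ of $\Phi_m$ modulo permutations. They are nondegenerate, with Morse index $m+\ind(z)$.
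Counting also the local minimum $u=0$, we see that the left-hand side of \eqref{eq-morse} is the Morse polynomial of $J_\ep$.

Both functionals are positive on the sets $\cn_{m,\ep}$, so $\{J_\ep\le-1\}=\{I_\ep\le-1\}$. By radial projection, this set is homotopy equivalent to $\{u:u_+\not\equiv0\}$. The latter is star-shaped about any positive function, hence contractible.
Thus the pair $(H^1_0(\Omega),\{J_\ep\le-1\})$ has trivial homology. All critical values of $J_\ep$ are nonnegative, so the Morse relations \cite{Ch} give \eqref{eq-morse}.
\end{proof}

\section{Annuli and their perturbations}\label{sec-ann}
Throughout this section $w(x)=|x|^{(n-2)/2}$, and we write $x=e^t\omega$ with $\omega\in S^{n-1}$.
By Proposition \ref{prop-fin} and the observation after \eqref{eq-weight}, we may use $\rho^w_m$ in place of $\rho_m$, both to test resonance and to compute $e_m$.

For $\Omega=A_T$, the function $\mathcal{G}_T(x,y)=w(x)w(y)G(x,y)$ is the Dirichlet Green's function of $-\pa_t^2-\Delta_{S^{n-1}}+(n-2)^2/4$ on $(-T,T)\times S^{n-1}$. On the whole cylinder the Green's function is $\mathcal{G}_\infty(x,y)=w(x)w(y)\gamma_n|x-y|^{2-n}$.
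Let $q_s$ be the Dirichlet heat kernel of $(-T,T)$, and let $k_s>0$ be the heat kernel of $-\Delta_{S^{n-1}}+(n-2)^2/4$. Then
\begin{equation}\label{eq-heat}
\begin{aligned}
M^w_{ij}&=-\int_0^\infty q_s(t_i,t_j)k_s(\omega_i,\omega_j)\,ds\qquad(i\ne j),\\
M^w_{ii}&=\int_0^\infty\big((4\pi s)^{-1/2}-q_s(t_i,t_i)\big)k_s(\omega_i,\omega_i)\,ds=:\tau_T(t_i).
\end{aligned}
\end{equation}
Let $g_T(\vartheta)$ be the value of $\mathcal{G}_T$ at two points of the middle sphere $\{t=0\}$ whose angular distance is $\vartheta$. Put
\[\Theta(T)=\tau_T(0)-g_T(\pi),\qquad\Gamma=\{(\omega,-\omega):\omega\in S^{n-1}\}\subset F_2.\]
The first part of the next lemma adapts to the cylinder the dilation argument of \cite{GT}.

\begin{lem}\label{lem-ann}
Let $\Omega=A_T$.
\begin{enumerate}
\item At a critical point of $\rho^w_m$, all the points lie on the middle sphere.
\item The critical set of $\rho_2^w$ is $\Gamma$, and $\rho_2^w=\Theta(T)$ on $\Gamma$. The Hessian is positive definite in $(t_1,t_2)$. On the normal space of $\Gamma$ it is nondegenerate with index $n-1$.
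\item The function $\Theta$ is strictly decreasing and vanishes at $T_*$.
\item If $T\ge T_*$ and $m\ge3$, then $\rho^w_m<0$ at every critical point.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The kernel $q_s$ is log-concave on $(-T,T)^2$ by \cite{BL}, and $q_s(-t,-t')=q_s(t,t')$. So it is maximal at the origin and nonincreasing along rays. In fact
\[(t\pa_t+t'\pa_{t'})q_s(t,t')<0\quad\text{for }(t,t')\ne(0,0).\]
Otherwise $q_s$ would be constant on a segment from the origin, and by analyticity on the whole ray, although it vanishes on the boundary.
Let $\Lambda$ be the positive unit eigenvector of $M^w$. By \eqref{eq-heat},
\[\sum_it_i\pa_{t_i}\rho^w_m=-\sum_{i,j}\Lambda_i\Lambda_j\int_0^\infty\big[(t\pa_t+t'\pa_{t'})q_s\big](t_i,t_j)\,k_s(\omega_i,\omega_j)\,ds.\]
This is positive unless all the $t_i$ vanish.

(2) Since $q_s$ is maximal at the origin, $\pa_t^2\mathcal{G}_T\le0$ at pairs of distinct points of the middle sphere. The equation for $\mathcal{G}_T$ then gives $\Delta_{S^{n-1}}g_T>0$ for $0<\vartheta\le\pi$.
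As $g_T$ is a zonal function which is smooth at $\vartheta=\pi$, it follows that $g_T'<0$ on $(0,\pi)$ and $g_T''(\pi)>0$.
On the middle sphere $\rho_2^w=\tau_T(0)-g_T(\vartheta)$. Together with (1) and the symmetry $t\mapsto-t$, this identifies the critical set. It also shows that the Hessian is negative definite in the $n-1$ angular directions normal to $\Gamma$.

By the same symmetry, the first $t$-derivatives of $M^w$ vanish when $t_1=t_2=0$. So there are no mixed terms between the $t$-directions and the angular ones, and the Hessian in $(t_1,t_2)$ is that of $\Lambda^TM^w\Lambda$ with $\Lambda$ fixed.
By \eqref{eq-heat}, every entry of $M^w$ has a nonnegative Hessian in these variables. Moreover $\tau_T''(0)>0$, because a suitable multiple of $q_s(t,t)$ converges in $C^2$ to $\cos^2(\pi t/2T)$ as $s\to\infty$. This proves (2).

(3) Let $\mu_l=l+(n-2)/2$, and let $Z_l(\omega\cdot\omega')$ be the kernel of the projection on the spherical harmonics of degree $l$. Then
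\[Z_l(\pm1)=(\pm1)^l\,2\mu_l\gamma_n\binom{l+n-3}l.\]
By separation of variables, on the middle sphere
\[\mathcal{G}_\infty-\mathcal{G}_T=\sum_{l\ge0}\frac{1-\tanh(\mu_lT)}{2\mu_l}Z_l.\]
At antipodal points $\mathcal{G}_\infty=2^{2-n}\gamma_n$. Hence
\[\frac{\Theta(T)}{4\gamma_n}=\sum_{l\text{ even}}\binom{l+n-3}l\frac1{1+e^{2\mu_lT}}-2^{-n}.\]
The right-hand side decreases strictly from $+\infty$ to $-2^{-n}$. Its zero is given by \eqref{eq-T}.

(4) By the Perron--Frobenius theorem, $\rho^w_m$ is strictly smaller than the least eigenvalue of any proper principal submatrix. So on the middle sphere $\rho^w_m<\rho_2^w(x_1,x_2)\le\Theta(T)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ann}]
All the domains in question have Euler characteristic $1+(-1)^{n-1}$.

\medskip\noindent(1) Let $T>T_*$ and $m\ge2$. By Lemma \ref{lem-ann}, $\rho^w_m$ has no critical point with $\rho^w_m\ge0$. So $A_T$ is nonresonant and $e_m=0$. Formula \eqref{eq-deg} gives $d(A_T)=(-1)^{n-1}$.

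\medskip\noindent(2) By Hadamard's formula $\pa_T\rho_m<0$. So almost every $A_T$ is nonresonant, as in the proof of Theorem \ref{thm-cpt} (2).
Let the circle act orthogonally on $\mr^n$, with fixed point set $\{0\}$ if $n$ is even and a line if $n$ is odd. The map $\nabla\rho_m^w$ is equivariant under the diagonal action. Its Brouwer degree therefore equals that of its restriction to the fixed point set; see \cite{IV}.

If $n$ is even, $F_m$ contains no fixed point. So all $e_m$ vanish, and $d(A_T)=-1$.
If $n$ is odd, the line meets the middle sphere in only two points. By Lemma \ref{lem-ann} (1), $e_m=0$ for $m\ge3$.
For $m=2$, the restriction has two critical points. They are nondegenerate minima, and the value there is $\Theta(T)>0$. So $e_2=1$ and $d(A_T)=2-1-1=0$.

\medskip\noindent(3) Let $T=T_*$. For $h\in C^\infty(S^{n-1})$ and small $s>0$, consider
\[\Omega^s=\{r\omega:\ \omega\in S^{n-1},\ e^{-T}<r<e^T-sh(\omega)\}.\]
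By \eqref{eq-weight} and Remark \ref{rem-unif}, the critical points of $\rho^w_m$ in $\Omega^s$ with $\rho^w_m\ge0$ have bounded $m$ and stay in a compact set. As $s\to0$, they accumulate at critical points of the same kind for $A_T$.
By Lemma \ref{lem-ann}, for small $s$ there is none with $m\ge3$, and those with $m=2$ lie near $\Gamma$.

By Lemma \ref{lem-ann} (2), we may apply Lemma \ref{lem-red} in a tubular neighborhood of $\Gamma$, with $j=n-1$. Since $\Theta(T)=0$, the reduced function on $\Gamma\cong S^{n-1}$ is
\[\hat\rho_s=sf+O(s^2)\quad\text{in }C^1(S^{n-1}),\]
where $f$ is the $s$-derivative of $\rho_2^w$ on $\Gamma$ at $s=0$.
The eigenvector on $\Gamma$ is $(1,1)/\sqrt2$. So Hadamard's formula gives, for some $c>0$,
\begin{equation}\label{eq-f}
f(\omega)=c\int_{S^{n-1}}h(\omega')\,\Pi(\omega\cdot\omega')^2\,d\omega',\qquad\Pi=\sum_{l\text{ even}}\frac{Z_l}{\cosh(\mu_lT)}.
\end{equation}
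Here we used that, on the outer sphere, $\pa_\nu G(\cdot,\omega)+\pa_\nu G(\cdot,-\omega)$ is a constant multiple of $\Pi(\omega\cdot\omega')$.

We claim that every even polynomial $f$ on $S^{n-1}$ arises from some $h$.
Write $\Pi=a+\Pi_1$, where $a>0$ is the term with $l=0$. Then $\Pi^2=a^2+2a\Pi_1+\Pi_1^2$.
A product of positive definite kernels is positive definite, so $\Pi_1^2$ has nonnegative coefficients with respect to the $Z_l$. Hence the coefficient of $Z_l$ in $\Pi^2$ is positive for every even $l$.
Thus \eqref{eq-f} acts on each space of even spherical harmonics as multiplication by a positive number. This proves the claim.

Given $k\in\mathbb{Z}$, choose a nonempty compact set $W$ with smooth boundary, contained in an open hemisphere, such that $\chi(W)=(-1)^{n-1}-k$. This is possible because $n-1\ge2$: take a regular neighborhood of a suitable finite planar graph, not necessarily connected.
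By $C^1$ approximation, there is an even polynomial $f$ which has $0$ as a regular value and for which $\{f\ge0\}$ is diffeomorphic to $W\cup(-W)$. Choose $h$ so that \eqref{eq-f} holds.

For small $s>0$, the critical points of $\hat\rho_s$ are close to those of $f$, and $\hat\rho_s$ has the sign of $f$ at each of them. So $\Omega^s$ is nonresonant.
The field $-\nabla f$ points out of $\{f\ge0\}$. By the Poincar\'e--Hopf theorem, the degree of $\nabla f$ on $\{f>0\}$ is $(-1)^{n-1}\cdot2\chi(W)$. Lemma \ref{lem-red} now gives
\[2e_2(\Omega^s)=(-1)^{n-1}\cdot(-1)^{n-1}\cdot2\chi(W)=2\chi(W).\]
By \eqref{eq-deg}, we conclude that $d(\Omega^s)=(-1)^{n-1}-\chi(W)=k$ for all small $s>0$.
\end{proof}

\end{document}
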